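# Nonlinear stability of the periodic traveling wave solutions of the defocusing Davey-Stewartson II system on the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whitham modulation theory and numerical computations have recently indicated that the periodic traveling waves of the defocusing Davey-Stewartson II (DSII) system are linearly stable. Here we prove that they are nonlinearly stable on the whole plane, for every amplitude, phase profile and inclination. Specifically: 1. We represent each wave in terms of the arguments of two eigenfunctions of the Lax pair. 2. We use this representation to obtain an exact conservation law whose density is a sum of squares. 3. We prove that every perturbation that is small in $L^2\cap L^{6/5}$ gives rise to a global solution, which stays close in $L^2$ to a modulated copy of the wave, uniformly in time. 4. We deduce spectral stability with respect to perturbations of every wavelength and direction.

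## 1. Introduction

The Davey-Stewartson systems [8] describe a two-dimensional wave envelope $\psi$ interacting with a real mean field $\Psi$. This work concerns the integrable variant known as the defocusing DSII system,
$$
i\psi_t+\tfrac12\Box\psi+\Psi\psi=0,\qquad \Delta\Psi=-\Box|\psi|^2, \tag{1.1}
$$
where $\Box=\partial_x^2-\partial_y^2$. Its Cauchy problem for decaying data is well understood [15, 16]. The system also has periodic traveling waves [3], to which that theory does not apply.

Biondini, Chernyavsky, Lin and Ringland [2] derived the Whitham equations for these waves and used them to predict linear stability. Their explicit stability calculations concern flat-phase waves with crests parallel to the $y$-axis, under long longitudinal or transverse perturbations. Oblique perturbations, finite wavelengths and inclined waves were examined numerically, and a rigorous treatment was left open.

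In one dimension, the elliptic waves of the defocusing nonlinear Schrödinger (NLS) equation are spectrally stable [5], and orbital stability under subharmonic perturbations is studied in [5, 9]. Localized perturbations are harder, because there is no spectral gap. Bukieda and de Rijk [6] recently proved stability up to modulation in that setting for the Korteweg-de Vries equation, and we adopt their notion of stability. In two dimensions, for the KP-II equation, line solitons are nonlinearly stable [13, 14] and periodic waves are linearly stable under doubly periodic perturbations [11]. The approach of [5, 6, 9] uses a higher-order energy with a positive leading term. For (1.1) the Hamiltonian is indefinite, and we construct a different functional.

The purpose of this work is to prove nonlinear stability under localized perturbations for all the periodic waves of (1.1). The prediction of [2] follows as a consequence.

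**The periodic solutions.** Up to translations, phase rotations, Galilean transformations and constant shifts of $\Psi$, the waves with nonconstant modulus are determined by three numbers $0\le\lambda_1<\lambda_2<\lambda_3$, a sign, and the angle $\alpha$ of the wavevector [2, section 3]. We rotate the axes so that the wave depends only on $x$. The system keeps the form (1.1), where from now on
$$
\Box=\cos2\alpha\,(\partial_x^2-\partial_y^2)-2\sin2\alpha\,\partial_x\partial_y=\nabla\cdot\mathsf H\nabla,
$$
with $\mathsf H$ a constant symmetric matrix. Set
$$
d=\pm\sqrt{\lambda_1},\qquad \delta=\sqrt{\lambda_3}-\sqrt{\lambda_2},\qquad M=\sqrt{\lambda_2\lambda_3},\qquad \Sigma=\lambda_1+\lambda_2+\lambda_3=d^2+\delta^2+2M .
$$
The wave is then the stationary solution $\psi=R(x)$, $\Psi=\Psi_o(x)=\cos2\alpha\,(\Sigma/2-|R|^2)$, where
$$
R''=(2|R|^2-\Sigma)R,\qquad R(0)=d,\qquad R'(0)=iM. \tag{1.2}
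$$
Indeed, the first integrals of (1.2) give the formulas of [2]:
$$
|R|^2=\lambda_1+(\lambda_2-\lambda_1)\operatorname{sn}^2\!\Big(\sqrt{\lambda_3-\lambda_1}\,x,\ \frac{\lambda_2-\lambda_1}{\lambda_3-\lambda_1}\Big),\qquad \operatorname{Im}(\bar RR')=\pm\sqrt{\lambda_1\lambda_2\lambda_3}.
$$
The flat-phase waves are those with $\lambda_1=0$.

For a perturbed solution $\psi=R+v$ we take the mean field for which $\Psi-\Psi_o$ is square integrable. With $\mathcal T=-\Box\Delta^{-1}$, the system becomes
$$
iv_t+\tfrac12\Box v+\Psi_ov+(R+v)\,\mathcal T\big(2\operatorname{Re}(\bar Rv)+|v|^2\big)=0,\qquad v|_{t=0}=v_o. \tag{1.3}
$$

**Main results.** We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^2)$.

**Theorem 1.** *Let $0\le\lambda_1<\lambda_2<\lambda_3$. There are $\varepsilon_o,C>0$ such that the following holds for every $\alpha$ and either sign of $d$. If*
$$
\varepsilon:=\|v_o\|_2+\|v_o\|_{6/5}\le\varepsilon_o,
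$$
*then (1.3) has a unique global solution $v\in C(\mathbb R;L^2)\cap L^4_{\rm loc}(\mathbb R;L^4)$. For every $t\in\mathbb R$ there are real functions $\zeta(t),\gamma(t)\in H^1(\mathbb R^2)$ such that*
$$
\big\|\psi(t)-e^{i\gamma(t)}R(x+\zeta(t))\big\|_2+\|\nabla\zeta(t)\|_2+\|\nabla\gamma(t)\|_2\le C\varepsilon, \tag{1.4}
$$
$$
\|\zeta(t)\|_2+\|\gamma(t)\|_2+\|v(t)\|_2\le C\varepsilon(1+|t|). \tag{1.5}
$$
*Moreover, for every $t$ and every disk $K$ of radius at least one,*
$$
\inf_{\gamma_o,x_o\in\mathbb R}\ |K|^{-1/2}\,\big\|\psi(t)-e^{i\gamma_o}R(x+x_o)\big\|_{L^2(K)}\le C\varepsilon. \tag{1.6}
$$

**Theorem 2.** *The group $U(t)$ generated by the linearization of (1.3) satisfies*
$$
\|U(t)v_o\|_2\le C(1+|t|)\big(\|v_o\|_2+\|v_o\|_{6/5}\big). \tag{1.7}
$$
*For every real Bloch wavevector, all eigenvalues of the linearized problem are purely imaginary.*

The proof draws on three known ideas. The use of a Miura-type transformation to prove $L^2$ stability is due to Merle and Vega [12], and was carried to two dimensions in [14]. The representation of periodic waves by squared eigenfunctions is classical (e.g., see [7]). Completing squares up to a divergence is the device of Bogomolny [4]. The new ingredient is the identity (3.2), which couples two Miura variables.

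In section 2 we introduce the Lax pair and represent the waves through two angles. In section 3 we derive the conservation law. In section 4 we construct the eigenfunctions of the perturbed wave, and in section 5 we prove both theorems. Section 6 contains some final remarks. Two calculations and the local Cauchy theory are placed in the appendix.

Bars denote complex conjugation, $\langle\cdot\rangle$ denotes a period average, and $H^\infty=\bigcap_kH^k(\mathbb R^2)$. Constants implied by $\lesssim$ depend only on $\lambda_1,\lambda_2,\lambda_3$.

## 2. Lax pair and two-angle representation of the periodic solutions

### 2.1 The Lax pair and its logarithmic form

Let $D=\partial_x+i\partial_y$, $\bar D=\partial_x-i\partial_y$ and $c=\frac i4e^{-2i\alpha}$, so that $\frac i2\Box=c\bar D^2-\bar cD^2$. Define
$$
V=c\,(\Sigma-2|R|^2)-2c\,\bar D^2\Delta^{-1}(|\psi|^2-|R|^2).
$$
Then $2\operatorname{Im}V=\Psi$, and (1.1) reads
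$$
\psi_t=c\bar D^2\psi-\bar cD^2\psi+(V-\bar V)\psi,\qquad DV=-2c\bar D|\psi|^2. \tag{2.1}
$$
We write the usual Lax pair [1] in terms of the real-linear operators
$$
\begin{aligned}
\mathcal Lu&=Du-\psi\bar u,\\
\mathcal Bu&=c\bar D^2u+Vu+\bar c\,\big(\psi D\bar u-(D\psi)\bar u\big),\\
\mathcal Au&=c\bar D^2u+Vu+c\,\big(\psi\bar D\bar u+2(\bar D\psi)\bar u\big).
\end{aligned}
$$
For smooth solutions of (2.1) one has (see appendix A.1)
$$
\mathcal L_t+\mathcal L\mathcal B=\mathcal A\mathcal L. \tag{2.2}
$$
Suppose that $u=e^w$, with $w=a+i\theta$, solves $\mathcal Lu=0$ and $u_t=\mathcal Bu$. The first equation becomes
$$
Dw=\psi e^{-2i\theta}. \tag{2.3}
$$
Substituting $\psi=e^{w-\bar w}Dw$ in the second gives
$$
w_t=\tfrac i2\Box w+c(\bar Dw)^2-\bar c(Dw)^2+2\bar c\,Dw\,D\bar w+V. \tag{2.4}
$$

### 2.2 The periodic solutions

**Auxiliary functions.** For $\chi\in\mathbb R$, let $s=s(\chi)$ be the root $s>|d|$ of
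$$
(s^2-d^2)\sin^2\chi+\delta s=M-d^2. \tag{2.5}
$$
The derivative of the left-hand side with respect to $s$ is
$$
\Omega=2s\sin^2\chi+\delta\ge\delta .
$$
Also, $M-d^2-\delta|d|=(\sqrt{\lambda_2}-|d|)(\sqrt{\lambda_3}+|d|)>0$. Hence the root exists, is unique, and is a smooth $\pi$-periodic function of $\chi$. In particular $s$, $\Omega$ and
$$
p_1=\tfrac12(s+d),\qquad p_2=\tfrac12(s-d)
$$
are bounded above and below by positive constants.

Given two angles $\theta_1,\theta_2$, put $\chi=\theta_1-\theta_2$ and
$$
F(\theta_1,\theta_2)=i\big(p_1(\chi)e^{2i\theta_1}-p_2(\chi)e^{2i\theta_2}\big).
$$
By (2.5),
$$
|F|^2=d^2+4p_1p_2\sin^2\chi=M-\delta s. \tag{2.6}
$$
With $h_1=p_1-p_2\cos2\chi$ and $h_2=p_1\cos2\chi-p_2$, we also have
$$
Fe^{-2i\theta_1}=-p_2\sin2\chi+ih_1,\qquad Fe^{-2i\theta_2}=-p_1\sin2\chi+ih_2,\qquad h_1-h_2=\Omega-\delta. \tag{2.7}
$$

**Recovery of the wave.** Let $\kappa_1=(d-\delta)/2$ and $\kappa_2=(d+\delta)/2$. Define $\theta^o_1(x)$ and $\theta^o_2(x)$ by
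$$
(\theta_j^o)'=h_j(\chi^o)-\kappa_j,\qquad \theta_j^o(0)=-\pi/4,\qquad \chi^o=\theta_1^o-\theta_2^o .
$$
Then $(\chi^o)'=\Omega(\chi^o)$. Thus $\chi^o$ is a diffeomorphism of $\mathbb R$, and $\chi^o(x+L)=\chi^o(x)+\pi$ for some $L>0$. In the rest of this section all quantities are evaluated on these angles.

Differentiating (2.5) gives $p_1'=p_2'=-2p_1p_2\sin2\chi^o$. By (2.7), the functions $f_j=\sqrt{p_j}\,e^{i\theta_j^o}$ therefore satisfy
$$
f_j'=F\bar f_j-i\kappa_jf_j. \tag{2.8}
$$
Since $F=i(f_1^2-f_2^2)$, setting $S=f_1^2+f_2^2$ we obtain
$$
F'=idF-\delta S,\qquad S'=(2s+\delta)F-idS. \tag{2.9}
$$
It follows that $F''=-(d^2+\delta^2+2\delta s)F=(2|F|^2-\Sigma)F$. At $x=0$ we have $F=d$, $S=-is$ and $\delta s=M-d^2$, so $F'=iM$. Comparison with (1.2) yields
$$
R=F(\theta_1^o,\theta_2^o). \tag{2.10}
$$

**Background eigenfunctions.** Let $M_1=M+\delta d$, $M_2=M-\delta d$ and
$$
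w_j^o=\tfrac12\log p_j+i\theta_j^o+\kappa_jy+\tfrac12M_j\,t\sin2\alpha .
$$
By (2.8), $u=e^{w_j^o}$ solves $\mathcal Lu=0$ with $\psi=R$. In appendix A.1 we check that it also solves $u_t=\mathcal Bu$, and that
$$
\langle h_1/p_1\rangle>0>\langle h_2/p_2\rangle. \tag{2.11}
$$

## 3. Sum-of-squares identity and conservation law

**The identity.** Let $\psi$ be any smooth function, and let $w_j=a_j+i\theta_j$, $j=1,2$, be two smooth solutions of (2.3). Put
$$
\chi=\theta_1-\theta_2,\qquad b=a_1-a_2+\delta y,
$$
and evaluate $s$, $\Omega$ and $p_j$ at $\chi$. The three quantities
$$
r=\psi-F(\theta_1,\theta_2),\qquad X=b_x-d\sin2\chi+i(\chi_x-\Omega),\qquad Y=b_y+i\chi_y
$$
vanish for $(\psi,w_1,w_2)=(R,w_1^o,w_2^o)$. Define
$$
\mathcal E=\frac1\Omega\Big(\delta|r|^2+\frac s2\big(|X|^2+|Y|^2\big)\Big). \tag{3.1}
$$
This density is comparable to $|r|^2+|X|^2+|Y|^2$. We claim that
$$
\mathcal E=|\psi|^2+M-s\chi_x-d\big[(\theta_1+\theta_2)_x+(a_1+a_2)_y\big]+\frac s\Omega\big(b_x\chi_y-b_y\chi_x-d\sin2\chi\,\chi_y\big). \tag{3.2}
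$$

To prove this, note that $D(b+i\chi)=Dw_1-Dw_2+i\delta$. Equations (2.3) and (2.7) then give
$$
X+iY=r\,(e^{-2i\theta_1}-e^{-2i\theta_2}),
$$
whence $|X|^2+|Y|^2=4|r|^2\sin^2\chi+2\operatorname{Im}(\bar XY)$. Since $\Omega=2s\sin^2\chi+\delta$,
$$
\mathcal E=|r|^2+\frac s\Omega\operatorname{Im}(\bar XY)=|r|^2+sb_y+\frac s\Omega\big(b_x\chi_y-b_y\chi_x-d\sin2\chi\,\chi_y\big). \tag{3.3}
$$
On the other hand, by (2.3),
$$
2\operatorname{Re}(\psi\bar F)=2p_1\operatorname{Im}Dw_1-2p_2\operatorname{Im}Dw_2=s(\chi_x+b_y-\delta)+d\big[(\theta_1+\theta_2)_x+(a_1+a_2)_y\big].
$$
We insert this and (2.6) in $|r|^2=|\psi|^2-2\operatorname{Re}(\psi\bar F)+|F|^2$. The terms $sb_y$ and $\delta s$ cancel in (3.3), and (3.2) follows.

**The conservation law.** Every term of (3.2) after $|\psi|^2+M$ is a divergence. For the Jacobian term, let $\Gamma(\chi)$ be a primitive of $s/\Omega$. That term equals $b_x\Gamma_y-b_y\Gamma_x$, and
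$$
(b_x\Gamma_y-b_y\Gamma_x)_t=(b_t\Gamma_y-b_y\Gamma_t)_x+(b_x\Gamma_t-b_t\Gamma_x)_y .
$$
Now suppose that $\psi$ solves (1.1) and that $w_1,w_2$ solve (2.3) at each time. Using the local conservation of mass, we obtain
$$
\mathcal E_t=\nabla\cdot\mathbf J, \tag{3.4}
$$
where
$$
\mathbf J=-\operatorname{Im}(\bar\psi\,\mathsf H\nabla\psi)-\begin{pmatrix}s\chi_t+d(\theta_1+\theta_2)_t\\ d(a_1+a_2)_t\end{pmatrix}+\frac s\Omega\begin{pmatrix}b_t\chi_y-b_y\chi_t\\ b_x\chi_t-b_t\chi_x-d\sin2\chi\,\chi_t\end{pmatrix}.
$$

## 4. Eigenfunctions of the perturbed wave

To use (3.4), we need solutions of (2.3) that are localized perturbations of $w_1^o$ and $w_2^o$. Until the end of section 5.2 we assume that $v_o\in C_c^\infty$. We fix a time $T$ smaller than the lifespan $T_*$ of the solution, so that $v\in C^1([0,T];H^\infty)$ by appendix A.2.

### 4.1 A linear estimate

**Lemma.** *Let $g(x)>0$ and $\beta(x)$ be smooth, real and $L$-periodic, with $\langle\beta\rangle\ne0$. There is a linear map $\mathbf G\mapsto z$, taking real vector fields in $L^{6/5}(\mathbb R^2)$ to real functions, such that*
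$$
\nabla\cdot(g\nabla z)+\beta z_y=\nabla\cdot\mathbf G,\qquad \|z\|_2+\|z\|_3\le C_{g,\beta}\|\mathbf G\|_{6/5}.
$$

*Proof.* In this proof constants depend on $g$ and $\beta$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R_x)$. By density we may take $\mathbf G\in C_c^\infty$.

The Fourier transform in $y$ leads to the operator
$$
A_\eta\phi=(g\phi')'-\eta^2g\phi+i\eta\beta\phi .
$$
For $\eta\neq0$ it maps $H^1(\mathbb R)$ bijectively onto $H^{-1}(\mathbb R)$, by the Lax-Milgram theorem. Let $A_\eta\phi=f\in L^2(\mathbb R)$. Multiplying by $\bar\phi$, integrating, and taking real and imaginary parts, we find
$$
\|\phi'\|^2+\eta^2\|\phi\|^2+|\eta|\Big|\int\beta|\phi|^2\,dx\Big|\lesssim\|f\|\|\phi\| .
$$
Since $\beta-\langle\beta\rangle$ has a bounded primitive, integration by parts gives
$$
|\eta|\Big|\int(\beta-\langle\beta\rangle)|\phi|^2dx\Big|\lesssim|\eta|\|\phi\|\|\phi'\|\lesssim\|f\|\|\phi\| .
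$$
With $\mu=|\eta|+\eta^2$, these two bounds and the equation yield
$$
\mu\|\phi\|+\mu^{1/2}\|\phi'\|+\|(g\phi')'\|\lesssim\|f\|.
$$
We apply the inequality $\|u\|_{L^6}\lesssim\|u\|^{2/3}\|u'\|^{1/3}$ to $g\phi'$ and to $\phi$. As $|\eta|^{8/5}\le\mu$, this gives
$$
\|\phi'\|_{L^6}+|\eta|\|\phi\|_{L^6}\lesssim\big(\mu^{-1/3}+|\eta|\mu^{-5/6}\big)\|f\|\lesssim|\eta|^{-1/3}\|f\| .
$$

Define $\hat z=A_\eta^{-1}(\hat G_1'+i\eta\hat G_2)$. The operator $A_\eta$ is symmetric for the bilinear pairing, so
$$
\int\hat zf\,dx=\int(-\hat G_1\phi'+i\eta\hat G_2\phi)\,dx .
$$
Hence $\|\hat z(\cdot,\eta)\|\lesssim|\eta|^{-1/3}\|\hat{\mathbf G}(\cdot,\eta)\|_{L^{6/5}_x}$. Minkowski's inequality and the Sobolev embedding $L^{6/5}(\mathbb R)\subset\dot H^{-1/3}(\mathbb R)$ then give
$$
\|z\|_2\lesssim\big\||\eta|^{-1/3}\hat{\mathbf G}\big\|_{L^2_\eta L^{6/5}_x}\le\big\||\eta|^{-1/3}\hat{\mathbf G}\big\|_{L^{6/5}_xL^2_\eta}\lesssim\|\mathbf G\|_{6/5}.
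$$
The function $z$ is real because conjugation takes $A_\eta$ to $A_{-\eta}$.

Finally,
$$
(1-\Delta)(gz)=gz-\nabla\cdot\mathbf G-(g'z)_x+(\beta z)_y .
$$
Thus $gz\in W^{1,6/5}+H^1\subset L^3$, with the required bound. ∎

### 4.2 Eigenfunctions at the initial time

Fix $j$. At $t=0$ we look for $w_j=w_j^o+\omega_j$, and we write $\vartheta=\operatorname{Im}\omega_j$. In this subsection $p_j$ and $h_j$ are the background functions of $x$. With $B=Dw_j^o=\frac12(\log p_j)'+ih_j$, equation (2.3) reads
$$
D\omega_j=N(\vartheta):=B(e^{-2i\vartheta}-1)+v_o\,e^{-2i\theta_j^o-2i\vartheta}. \tag{4.1}
$$
A real part for $\omega_j$ exists exactly when $N-iD\vartheta$, regarded as a vector field, is curl-free. This is the condition
$$
\Delta\vartheta=\operatorname{Im}\bar DN(\vartheta). \tag{4.2}
$$
Put $N_1=N+2iB\vartheta$ and $z=p_j\vartheta$. Then (4.2) becomes
$$
\nabla\cdot(p_j^{-1}\nabla z)+2(h_j/p_j)\,z_y=\partial_x\operatorname{Im}N_1-\partial_y\operatorname{Re}N_1 .
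$$
By (2.11), the lemma applies to the left-hand side.

We have $|N_1(0)|=|v_o|$ and $|N_1(\vartheta)-N_1(\tilde\vartheta)|\lesssim(|\vartheta|+|\tilde\vartheta|+|v_o|)\,|\vartheta-\tilde\vartheta|$. By Hölder's inequality,
$$
\|N_1(\vartheta)-N_1(\tilde\vartheta)\|_{6/5}\lesssim\big(\|\vartheta\|_2+\|\tilde\vartheta\|_2+\|v_o\|_2\big)\|\vartheta-\tilde\vartheta\|_3 .
$$
For small $\varepsilon$, the contraction principle gives a solution with $\|\vartheta\|_2+\|\vartheta\|_3\lesssim\varepsilon$. Then $\|N\|_2\lesssim\varepsilon$, and (4.2) gives $\|\nabla\vartheta\|_2\lesssim\varepsilon$.

Consequently $N\in H^1$ and $\vartheta\in H^2$, and by iteration $\vartheta\in H^\infty$. We have obtained a smooth solution of (4.1) with
$$
\operatorname{Im}\omega_j,\ \nabla\omega_j\in H^\infty,\qquad \|\operatorname{Im}\omega_j\|_2+\|\nabla\omega_j\|_2\lesssim\varepsilon. \tag{4.3}
$$

### 4.3 Time evolution

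**Existence.** The equation $u_t=\mathcal Bu$ is ill posed on its own. We add a term that vanishes when $\mathcal Lu=0$, and solve
$$
u_t=\mathcal Bu+\bar D\mathcal Lu. \tag{4.4}
$$
The principal part is now $\Delta+c\bar D^2$, which is parabolic because $|c|=1/4$.

Let $w^*=w_j^o(x,y,t)+\omega_j(x,y)$, whose imaginary part $\theta^*$ does not depend on $t$. Put $u=e^{w^*}(1+n)$, with $n|_{t=0}=0$. Then (4.4) takes the form
$$
n_t=(\Delta+c\bar D^2)n+\mathcal Pn+f_*,\qquad f_*=e^{-w^*}(\mathcal B+\bar D\mathcal L-\partial_t)e^{w^*}.
$$
Here $\mathcal P$ is a real-linear operator of first order, whose coefficients are bounded together with all their spatial derivatives.

The source $f_*$ is a polynomial in $\nabla w^*$, $\nabla^2w^*$, $e^{-2i\theta^*}$, $\psi$, $\nabla\psi$, $V$ and their conjugates. It vanishes at the background values, and each argument differs from its background value by an element of $C([0,T];H^\infty)$. Hence $f_*\in C([0,T];H^\infty)$.

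The semigroup of $\Delta+c\bar D^2$ maps $H^k$ to $H^{k+1}$ with norm $O(1+t^{-1/2})$. Duhamel's formula therefore gives a unique solution $n\in C^1([0,T];H^\infty)$.

**Propagation of the constraint.** By (2.2), the function $Z=\mathcal Lu$ satisfies
$$
Z_t=\mathcal AZ+\mathcal L\bar DZ .
$$
Since $Dw^*=\psi(0)e^{-2i\theta^*}$, we have
$$
e^{-w^*}Z=Dn+(Dw^*)n-\psi e^{-2i\theta^*}\bar n+\big(v_o-v(t)\big)e^{-2i\theta^*}.
$$
This function belongs to $C^1([0,T];H^\infty)$ and vanishes at $t=0$. It solves a homogeneous parabolic equation of the type just considered, so it vanishes identically. Thus $\mathcal Lu=0$ and $u_t=\mathcal Bu$.

**Absence of zeros.** We use the similarity principle [17]. Fix $t$ and let $q=1+n$. The equation $\mathcal Lu=0$ shows that $|Dq|\le C_t|q|$.

Take a disk such that $|n|<1/2$ on and outside its boundary. The function $Dq/q$, defined as zero where $q=0$, is bounded. Its Cauchy transform over a larger disk provides a continuous function $\ell$ with $D\ell=Dq/q$ there, and $qe^{-\ell}$ is holomorphic. Its winding number along the boundary of the smaller disk is zero, so $q$ has no zeros.

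The branch of $\log(1+n)$ that vanishes at infinity therefore belongs to $C^1([0,T];H^\infty)$. Summarizing, $w_j=w^*+\log(1+n)$ solves (2.3) and (2.4) on $[0,T]$, and
$$
\theta_j-\theta_j^o,\quad \nabla(w_j-w_j^o),\quad \partial_t(w_j-w_j^o)\ \in\ C([0,T];H^\infty). \tag{4.5}
$$

## 5. Stability analysis of the periodic solutions

### 5.1 Bounds uniform in time

**The Lyapunov functional.** Form the density (3.1) from $w_1$ and $w_2$. Since $r$, $X$ and $Y$ vanish on the background,
$$
|r|+|X|+|Y|\lesssim|v|+\sum_{j=1,2}\big(|\theta_j-\theta_j^o|+|\nabla(w_j-w_j^o)|\big).
$$
Thus $\mathcal E(t)$ is integrable, and $\int\mathcal E(0)\lesssim\varepsilon^2$ by (4.3).

The background flux $\mathbf J^o$ is divergence-free by (3.4), and $\mathbf J-\mathbf J^o\in C([0,T];L^2)$ by (4.5). Let $\varphi\in C_c^\infty$ equal one on the unit disk, and let $\varphi_k(\mathbf x)=\varphi(\mathbf x/k)$. In two dimensions $\|\nabla\varphi_k\|_2=\|\nabla\varphi\|_2$, so
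$$
\Big|\int\big(\mathcal E(t)-\mathcal E(0)\big)\varphi_k\Big|\le\|\nabla\varphi\|_2\int_0^t\|\mathbf J-\mathbf J^o\|_{L^2(|\mathbf x|>k)}\,dt'\longrightarrow0
$$
as $k\to\infty$. Hence
$$
\int\mathcal E(t)=\int\mathcal E(0)\lesssim\varepsilon^2 . \tag{5.1}
$$

**The modulations.** Define $\xi$, $\zeta$ and $\gamma$ by
$$
\chi=\chi^o(\xi),\qquad \xi=x+\zeta,\qquad \tfrac12\gamma=\theta_1-\theta_1^o(\xi)=\theta_2-\theta_2^o(\xi).
$$
By (4.5), $\zeta,\gamma\in C^1([0,T];H^\infty)$. By (4.3), $\|\zeta(0)\|_2+\|\gamma(0)\|_2\lesssim\varepsilon$. From (2.10) and $(\chi^o)'=\Omega$ we get
$$
r=\psi-e^{i\gamma}R(\xi),\qquad \operatorname{Im}X=\Omega\zeta_x,\qquad \operatorname{Im}Y=\Omega\zeta_y .
$$
So (5.1) gives $\|r\|_2+\|\nabla\zeta\|_2\lesssim\varepsilon$.

Next let $W_j=w_j-w_j^o(\xi,y,t)$. Then $\operatorname{Im}W_j=\gamma/2$ and $\nabla W_j\in L^2$. By (2.3),
$$
DW_j=re^{-2i\theta_j}-(\partial_xw_j^o)(\xi)\,D\zeta .
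$$
Plancherel's theorem gives $\|\nabla W_j\|_2=\|DW_j\|_2\lesssim\varepsilon$. Therefore
$$
\|\Theta(t)\|_2\lesssim\varepsilon,\qquad \Theta:=|r|+|\nabla\zeta|+|\nabla W_1|+|\nabla W_2|. \tag{5.2}
$$
This proves (1.4) on $[0,T]$, with a constant independent of $T$.

### 5.2 Growth of the modulations

Call a function *admissible* if it equals $\nabla\cdot\mathbf A+A_0$, with $|\mathbf A|\lesssim\Theta$ and $|A_0|\lesssim\Theta+\Theta^2$. By the product rule, this class is preserved under multiplication by a fixed smooth periodic function of $\xi$.

We have $\nabla w_j=(\nabla w_j^o)(\xi)+O(\Theta)$. Hence $\Box w_j-(\Box w_j^o)(\xi)$ is admissible, and so is the corresponding difference of the quadratic terms in (2.4). Subtract from (2.4) the same equation for $w_j^o$, evaluated at $\xi$, and take imaginary parts. We find that
$$
2(\theta_j^o)'(\xi)\,\zeta_t+\gamma_t-\big(\Psi-\Psi_o(\xi)\big)
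$$
is admissible for $j=1,2$. The difference of these two expressions is $2\Omega\zeta_t$. It follows that $\zeta_t$ and $\gamma_t-(\Psi-\Psi_o(\xi))$ are both admissible.

For the mean field, put $\tilde\rho=|R(\xi)|^2$. Then $\Psi-\Psi_o(\xi)\in L^2$, and
$$
\Delta\big(\Psi-\Psi_o(\xi)\big)=-\Box(|\psi|^2-\tilde\rho)+2(\cos2\alpha\,\partial_y+\sin2\alpha\,\partial_x)\,\tilde\rho_y .
$$
Here $|\psi|^2-\tilde\rho=O(\Theta+\Theta^2)$, and the chain rule gives $\tilde\rho_y=(\tilde\rho\zeta_y)_x-(\tilde\rho\zeta_x)_y$. Thus $\Psi-\Psi_o(\xi)$ is a finite sum of bounded Fourier multipliers applied to functions of size $O(\Theta+\Theta^2)$.

Let $\Pi$ be the Fourier projection onto the unit disk. Both $\Pi$ and $\Pi\nabla$ map $L^1+L^2$ boundedly into $L^2$. By (5.2),
$$
\|\Pi\zeta_t\|_2+\|\Pi\gamma_t\|_2\lesssim\varepsilon+\varepsilon^2 .
$$
We integrate in time and bound the high frequencies by (1.4). The result is
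$$
\|\zeta(t)\|_{H^1}+\|\gamma(t)\|_{H^1}\lesssim\varepsilon(1+t). \tag{5.3}
$$

### 5.3 General data and global existence

Let $v_o\in L^2\cap L^{6/5}$ be small, and approximate it in both norms by functions in $C_c^\infty$. Fix $t<T_*$. By appendix A.2 the approximating solutions eventually exist up to time $t$, and they converge there in $L^2$.

By (5.3), a subsequence of their modulations converges weakly in $H^1$ and almost everywhere. Fatou's lemma and weak lower semicontinuity then give (1.4) and (5.3) for $v(t)$.

Since $R$, $R'$ and $R''$ are bounded, we obtain for all $t<T_*$ the decomposition
$$
v=r+v_1,\qquad v_1=e^{i\gamma}R(x+\zeta)-R(x),\qquad \|r\|_2\lesssim\varepsilon,\qquad \|v_1\|_{H^1}\lesssim\varepsilon(1+t).
$$
In particular, (1.5) holds.

Suppose that $T_*<\infty$. Then $\|v(t_0)\|_2$ is bounded for $t_0<T_*$. Let $I=[t_0,t_0+\tau]$. Applying the Strichartz estimate to $r$ and the Sobolev inequality to $v_1$, we get
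$$
\big\|e^{i(t-t_0)\Box/2}v(t_0)\big\|_{L^4(I\times\mathbb R^2)}\lesssim\varepsilon+\tau^{1/4}\varepsilon(1+T_*).
$$
If $\varepsilon_o$ is small, the continuation criterion (A.2) holds with some $\tau>0$ independent of $t_0$. Taking $t_0>T_*-\tau$ gives a contradiction, so $T_*=\infty$.

Negative times follow from the symmetry $\psi(t)\mapsto-\bar\psi(-t)$, which replaces $d$ by $-d$ in (1.2). Finally, take $\gamma_o$ and $x_o$ to be the averages of $\gamma$ and $\zeta$ over $K$. Then (1.6) follows from (1.4) and Poincaré's inequality. This completes the proof of Theorem 1. ∎

### 5.4 Linear and spectral stability

Fix $v_o\in L^2\cap L^{6/5}$ and $t$. By appendix A.2, the solution of (1.3) with initial value $\sigma v_o$ equals $\sigma U(t)v_o+O(\sigma^2)$ in $L^2$ as $\sigma\to0$. Dividing (1.5) by $\sigma$ and passing to the limit gives (1.7).

By (2.10), $R(x+L)=e^{ik_oL}R(x)$ for some real $k_o$. The real and imaginary parts of $e^{-ik_ox}v$ therefore satisfy a linearized system with $L$-periodic coefficients. We complexify this system, and let $\mathcal M(k,\eta)$ be its generator on functions $e^{i(kx+\eta y)}\phi(x)$ with $\phi\in L^2(\mathbb R/L\mathbb Z;\mathbb C^2)$.

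For $\eta=0$ the generator is $\cos2\alpha$ times that of the defocusing NLS equation linearized about $R$. Its Bloch spectrum is purely imaginary by [5].

For $\eta\ne0$, the operator $\mathcal M(k,\eta)$ is a bounded perturbation of an elliptic operator in $x$ with constant coefficients. The order is two if $\cos2\alpha\ne0$, and one otherwise. So $\mathcal M(k,\eta)$ has compact resolvent and a fixed domain, and it depends smoothly on $(k,\eta)$.

Suppose that $\mathcal M(k_*,\eta_*)$, with $\eta_*\ne0$, has an eigenvalue with positive real part and eigenfunction $\phi_*$. The associated Riesz projection extends to a smooth family $P(k,\eta)$ of finite rank near $(k_*,\eta_*)$. On a small enough neighborhood there are $c_1,c_2>0$ such that
$$
\|e^{t\mathcal M}P\phi_*\|\ge c_1e^{c_2t},\qquad t\ge0 .
$$
Take a smooth function $\varphi\not\equiv0$ compactly supported in this neighborhood, and form the wave packet
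$$
\iint\varphi(k,\eta)\,e^{i(kx+\eta y)}\,[P(k,\eta)\phi_*](x)\,dk\,d\eta .
$$
Integration by parts in $(k,\eta)$ shows that it decays rapidly, so it belongs to $L^2\cap L^{6/5}$. By Parseval's identity for the Bloch transform, its evolution grows exponentially in $L^2$. This contradicts (1.7). Eigenvalues with negative real part are excluded in the same way, by letting $t\to-\infty$. This proves Theorem 2. ∎

## 6. Discussion and concluding remarks

We have shown that all the periodic traveling waves of the defocusing DSII system with nonconstant modulus are nonlinearly stable under small localized perturbations, up to modulation. The density (3.1) does not involve $\alpha$, which is why all inclinations are covered at once.

The functions $\zeta$ and $\gamma$ correspond to the two phases of the Whitham ansatz in [2]. Their gradients measure the deviations of the two local wavevectors. Estimate (1.4) thus says that these deviations remain small in $L^2$ for all time, with no assumption of scale separation.

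Several questions remain open. The $L^{6/5}$ condition enters only through the construction in section 4.2, and we do not know whether it can be removed. We have not proved that the perturbation decays, and we do not claim that the growth rate in (1.5) is sharp. The constants are not claimed to be uniform in the harmonic and soliton limits. Finally, the instabilities of the other Davey-Stewartson variants reported in [2] are outside the scope of this work.

## Appendix

### A.1 Identities

**1. The operator identity (2.2).** Let $Z=\mathcal Lu$, so that $Du=\psi\bar u+Z$ and $\bar D\bar u=\bar\psi u+\bar Z$. Then
$$
\begin{aligned}
D\bar D^2u&=(\bar D^2\psi)\bar u+(2\bar\psi\bar D\psi+\psi\bar D\bar\psi)u+|\psi|^2\bar Du+\bar D^2Z+\psi\bar D\bar Z+2(\bar D\psi)\bar Z,\\
D(Vu)&=(DV)u+V\psi\bar u+VZ,\\
D\big(\psi D\bar u-(D\psi)\bar u\big)&=\psi D^2\bar u-(D^2\psi)\bar u,\\
\psi\,\overline{\mathcal Bu}&=\bar c\,\psi D^2\bar u+\bar V\psi\bar u+c|\psi|^2\bar Du-c\,\psi(\bar D\bar\psi)u .
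\end{aligned}
$$
Combining these expressions gives
$$
\mathcal L\mathcal Bu=\mathcal AZ+\big(DV+2c\bar D|\psi|^2\big)u+\big(c\bar D^2\psi-\bar cD^2\psi+(V-\bar V)\psi\big)\bar u .
$$
By (2.1), the right-hand side is $\mathcal AZ+\psi_t\bar u=\mathcal A\mathcal Lu-\mathcal L_tu$.

**2. The background eigenfunctions.** Let $u=e^{\kappa_jy}f_j$ and $E_j=(R'-2i\kappa_jR)\bar f_j-|R|^2f_j$. From (2.8),
$$
\bar D^2u+(\Sigma-2|R|^2)u=e^{\kappa_jy}\big(E_j+(\Sigma-4\kappa_j^2)f_j\big),\qquad RD\bar u-R'\bar u=-e^{\kappa_jy}E_j .
$$
By (2.9), $R'-2i\kappa_jR=-2\delta f_j^2$. So (2.6) gives $E_j=-(2\delta p_j+|R|^2)f_j=-M_jf_j$. Since $\Sigma-4\kappa_j^2=2M_j$, we obtain
$$
\mathcal Bu=(c+\bar c)M_ju=\tfrac12M_j\sin2\alpha\;u,
$$
as claimed in section 2.2.

To prove (2.11), note from (2.5) that the constants $k_j=M_j-d^2$ satisfy
$$
k_j=2p_1p_2(1-\cos2\chi^o)+2\delta p_j>0 .
$$
Differentiating $(\log p_1)'=-2p_2\sin2\chi^o$ gives
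$$
\begin{aligned}
(\log p_1)''&=4p_1p_2\sin^22\chi^o-4p_2\Omega\cos2\chi^o\\
&=4\big(p_2(1-\cos2\chi^o)+\delta\big)h_1-4\delta p_1=2k_1\frac{h_1}{p_1}-4\delta p_1 .
\end{aligned}
$$
Exchanging $p_1$ and $p_2$ gives $(\log p_2)''=-2k_2h_2/p_2-4\delta p_2$. Averaging over a period, we find
$$
\langle h_1/p_1\rangle=2\delta\langle p_1\rangle/k_1>0,\qquad \langle h_2/p_2\rangle=-2\delta\langle p_2\rangle/k_2<0 .
$$

### A.2 Local Cauchy theory

The argument is the standard one used in [10] for decaying solutions. On an interval $I=[t_0,t_0+\tau]$, a solution of $iv_t+\frac12\Box v=f_1+f_2$ obeys the Strichartz estimate
$$
\|v\|_{L^\infty L^2}+\|v\|_{L^4L^4}\lesssim\|v(t_0)\|_2+\|f_1\|_{L^1L^2}+\|f_2\|_{L^{4/3}L^{4/3}} .
$$
The operator $\mathcal T$ is bounded on $L^2$ and $L^4$. In (1.3), we place the bounded linear terms and the quadratic terms in $L^1L^2$, and the cubic term in $L^{4/3}L^{4/3}$. Their total contribution is at most a constant times
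$$
\tau\|v\|_{L^\infty L^2}+\tau^{1/2}\|v\|_{L^4L^4}^2+\|v\|_{L^4L^4}^3, \tag{A.1}
$$
and differences satisfy the corresponding multilinear bounds.

Hence there is $\eta_o>0$, and for each $A>0$ there is $\tau_A>0$, with the following property. If
$$
\|v(t_0)\|_2\le A,\qquad \tau\le\tau_A,\qquad \big\|e^{i(t-t_0)\Box/2}v(t_0)\big\|_{L^4(I\times\mathbb R^2)}\le\eta_o, \tag{A.2}
$$
then Duhamel's map is a contraction on the set $\{\|v\|_{L^\infty L^2}\le A+1,\ \|v\|_{L^4L^4}\le2\eta_o\}$, and the solution exists on $I$. This gives a unique maximal solution in $C([0,T_*);L^2)\cap L^4_{\rm loc}([0,T_*);L^4)$.

For $T<T_*$, divide $[0,T]$ into finitely many short intervals on which $\|v\|_{L^4L^4}$ is small. Iterating the estimates over these intervals gives the three facts used in the text.

1. Initial values close to $v_o$ in $L^2$ have lifespan greater than $T$, and the solution depends continuously on them in $C([0,T];L^2)$.
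2. If $v_o\in H^\infty$, then $v\in C^1([0,T];H^\infty)$. Indeed, all derivatives of $R$ and $\Psi_o$ are bounded and $\mathcal T$ commutes with derivatives. By the Leibniz rule and the Gagliardo-Nirenberg inequalities, (A.1) holds for $k$ derivatives, with one factor in each term replaced by its $L^\infty H^k$ or $L^4W^{k,4}$ norm.
3. On any fixed time interval, the solution with initial value $\sigma v_o$ has Strichartz norm $O(\sigma)$ as $\sigma\to0$. Its nonlinear terms are then $O(\sigma^2)$, so it equals $\sigma U(t)v_o+O(\sigma^2)$ in $L^2$.
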